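\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{theoA}{Theorem}
\newtheorem{corA}[theoA]{Corollary}
\renewcommand{\thetheoA}{\Alph{theoA}}
\numberwithin{equation}{section}
\newcommand{\irr}{\operatorname{Irr}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\G}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\M}{\mathbf M}
\newcommand{\K}{\mathbf K}
\newcommand{\bC}{\mathbf C}
\newcommand{\bJ}{\mathbf J}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\cP}{\mathcal P}
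\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\sR}{{}^*\!R}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title{\bf The Character Triple Conjecture for groups of Lie type in non-defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Sp\"ath's Character Triple Conjecture, for all blocks and for characters of every defect, for the quasi-simple groups $\G^F$ of Lie type over $\mathbb F_q$ at all odd good primes $\ell$ that divide neither $q$ nor the order of the centre ($\ell\ne3$ in type ${}^3D_4$). For $\ell\geq5$ we deduce Dade's Projective Conjecture for every block of a finite group that covers a block of positive defect of such a normal subgroup. The proof applies the numerical blockwise Alperin Weight Conjecture, established in a recent preprint, at an auxiliary prime.
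\end{abstract}

\section*{Introduction}

Let $B$ be an $\ell$-block of a finite group. Dade's conjectures \cite{Dad94} express the number of characters of each defect in $B$ as an alternating sum over chains of $\ell$-subgroups. Sp\"ath \cite{Spa17} showed that Dade's Projective Conjecture holds for all finite groups once a stronger statement, her Character Triple Conjecture, is known for quasi-simple groups. Rossi \cite{RosRed} proved that the stronger statement itself reduces to these groups. In \cite{RosMax} he showed that its maximal defect case is equivalent to the inductive Alperin--McKay condition, and obtained that case for $\ell=2$. This equivalence gives no information on characters of positive height.

The main family to be considered is that of the groups of Lie type in characteristic different from $\ell$. Here An \cite{An01} proved Dade's invariant conjecture for general linear and unitary groups, and several families of small rank have been settled by calculation. Following ideas of Brou\'e, Fong and Srinivasan, Rossi \cite{RosCount,RosBrown} reduced the Character Triple Conjecture at good primes to a conjectural parametrisation of $e$-Harish-Chandra series. He obtained this parametrisation for certain series in types $A$ and $C$, using work of Brough and Sp\"ath \cite{RosHC}, and he treated the unipotent characters in types $A$, $B$ and $C$ \cite{RosUnip}. We prove the conjecture for all types, all blocks and all defects.

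\begin{theoA}\label{A}
Let $\G$ be a simple, simply connected algebraic group with a Frobenius endomorphism $F$ defining an $\mathbb F_q$-structure, such that $G=\G^F$ is quasi-simple. Let $\ell$ be an odd prime that is good for $\G$ and does not divide $q|Z(G)|$, with $\ell\neq3$ in type ${}^3D_4$. Then the Character Triple Conjecture holds at $\ell$ for every central quotient of $G$.
\end{theoA}

For example, this covers the symplectic and spin groups at every odd non-defining prime. It also has a consequence for groups that are far from simple.

\begin{corA}\label{B}
Let $\ell\geq5$, and let $X$ be a finite group with a normal subgroup $S$ to which Theorem \ref{A} applies. Then Dade's Projective Conjecture holds for every $\ell$-block of $X$ that covers a block of $S$ of positive defect.
\end{corA}

The main step is the following block-free form of \cite[Parametrisation B]{RosCount}. We write $\A(\G)$ for the group generated by inner, diagonal, field and graph automorphisms and by permutations of factors.

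\begin{theoA}\label{C}
Let $\G$ be semisimple and simply connected, let $\ell\nmid q$ be an odd good prime, and let $e$ be the order of $q$ modulo $\ell$. Put $X=G\rtimes\A(\G)$. For each $e$-cuspidal pair $(\bL,\lambda)$ there is a defect preserving, $X_{\bL,\lambda}$-equivariant bijection
\[\E(G,(\bL,\lambda))\longrightarrow\irr(N_G(\bL)\mid\lambda)\]
such that each $\chi$ and its image determine the same class in $H^2(X_\chi/G,\mathbb C^\times)$.
\end{theoA}

All three results depend on the numerical blockwise Alperin Weight Conjecture, proved in the preprint \cite{OAI}. We use only the following case, and only for large primes $r$.

\medskip
\noindent\textbf{(AWC)} \emph{An $r$-block with abelian defect groups has as many irreducible Brauer characters as its Brauer correspondent.}
\medskip

This statement involves neither heights nor character triples. To exploit it, we lift characters to a field extension of large prime degree by the Glauberman correspondence. The $e$-Harish-Chandra series then become blocks with abelian defect groups for a new prime $r$. Applied to two suitable extensions of $G$, (AWC) shows that certain characters have the largest possible number of characters above them. The obstructions to extending them therefore lie in Bogomolov multipliers, and these multipliers vanish. No calculation in extended Weyl groups is needed. The compatibility of the Glauberman correspondence with Lusztig induction goes back to Digne \cite{Dig99}, and Cotner \cite{Cot26} has recently applied this kind of base change to the Mackey formula.

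We do not treat the defining characteristic, the primes excluded in Theorem \ref{A}, or the Suzuki and Ree groups. In particular, Dade's conjecture for arbitrary finite groups remains open.

Section \ref{s1} fixes notation and collects the tools. The auxiliary prime is introduced in Section \ref{s2}. We prove Theorem \ref{C} in Section \ref{s3}, and Theorem \ref{A} and Corollary \ref{B} in Section \ref{s4}.

\section{Preliminaries and notation}\label{s1}

Subscripts on groups denote stabilisers, and $\chi_H$ is the restriction of a character $\chi$ to $H$. We write $k(X)=|\irr(X)|$. The defect of $\chi\in\irr(X)$ is given by $\ell^{d(\chi)}=|X|_\ell/\chi(1)_\ell$, and $\bl(\chi)$ is the block of $\chi$. For standard facts on characters and blocks we refer to \cite{Isa76,Nav98,Nav18}.

Let $G\unlhd A$, and let $H_1,H_2\leq A$ satisfy $GH_1=GH_2$. Let $\vartheta_i\in\irr(G\cap H_i)$ be $H_i$-invariant, and assume that $H_i$ contains the centraliser in $GH_i$ of a defect group of $\bl(\vartheta_i)$. By \cite[Definition 3.6 and Remark 3.7]{Spa17}, the relation $(H_1,G\cap H_1,\vartheta_1)\sim_G(H_2,G\cap H_2,\vartheta_2)$ means that there are projective representations $\cP_i$ of $H_i$ associated with $\vartheta_i$ such that:
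\begin{enumerate}[label=(\alph*)]
\item their factor sets come from the same factor set $\alpha$ of $GH_1/G$, and they take the same scalar values on $C_{GH_1}(G)$;
\item for all $G\leq J\leq GH_1$ and all irreducible projective representations $\cQ$ of $J/G$ with factor set $\alpha^{-1}$, the characters $\psi_i=\operatorname{tr}(\cP_i\otimes\cQ)$ of $J\cap H_i$ satisfy $\bl(\psi_1)^J=\bl(\psi_2)^J$.
\end{enumerate}

We need the conjecture only when $O_\ell(G)=1$. For a block $B$ of $G$, let $\mathcal C^d(B)_\pm$ consist of the pairs $(\sigma,\vartheta)$ in which $\sigma=\{1<Q_1<\dots<Q_n\}$ is a chain of $\ell$-subgroups with $(-1)^n=\pm1$, and $\vartheta\in\irr(G_\sigma)$ satisfies $d(\vartheta)=d$ and $\bl(\vartheta)^G=B$.

\begin{conj}[Character Triple Conjecture {\cite[Conjecture 6.3]{Spa17}}]
Let $G\unlhd A$ with $O_\ell(G)=1$, let $B$ be a block of $G$ of positive defect, and let $d\geq0$. There is an $A_B$-equivariant bijection $\mathcal C^d(B)_+/G\to\mathcal C^d(B)_-/G$ such that
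\[(A_{\sigma,\vartheta},G_\sigma,\vartheta)\sim_G(A_{\rho,\vartheta'},G_\rho,\vartheta')\]
whenever the orbits of $(\sigma,\vartheta)$ and $(\rho,\vartheta')$ correspond.
\end{conj}

We encode (a) by diagonal subgroups, as in the work of Dade and Marcus on graded equivalences. For $K\unlhd X$ and $Y\leq X$ put
\[K*Y=\{(x,y)\in X\times Y\mid xy^{-1}\in K\}\cong K\rtimes Y .\]
This group contains $K\times(K\cap Y)$ as a normal subgroup.

\begin{lem}\label{link}
Suppose that $\chi\times\ol\psi\in\irr(K\times(K\cap Y))$ extends to a character $\mu$ of $K*Y$. Then there are projective representations $\cP_1$ of $KY$ and $\cP_2$ of $Y$, associated with $\chi$ and $\psi$ and with a common factor set $\alpha$, such that for $K\leq J\leq KY$
\[\ind_{K*(J\cap Y)}^{J\times(J\cap Y)}\mu=\sum_{\cQ}\operatorname{tr}(\cP_1\otimes\cQ)\times\ol{\operatorname{tr}(\cP_2\otimes\cQ)} .\]
Here $\cQ$ runs over the irreducible projective representations of $J/K$ with factor set $\alpha^{-1}$. If $y\in C_Y(K)$ and $(y,y)\in\ker\mu$, then $\cP_1(y)$ and $\cP_2(y)$ are the same scalar.
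\end{lem}

\begin{proof}
Choose $\cP_1$ so that the values of $\alpha$ are roots of unity. As $\mu_{K\times1}$ is a multiple of $\chi$, the character $\mu$ is afforded by $(x,y)\mapsto\cP_1(x)\otimes\ol{\cP_2(y)}$ for some $\cP_2$ as in the statement. The formula follows by decomposing the twisted group algebra of $J/K$ as a bimodule.
\end{proof}

The \emph{Bogomolov multiplier} $B_0(\Gamma)$ of a finite group $\Gamma$ consists of the classes in $H^2(\Gamma,\mathbb C^\times)$ that vanish on all abelian subgroups. It is zero if it is zero for all Sylow subgroups. Gallagher's count of the characters above an $X$-invariant $\theta\in\irr(K)$ \cite[Chapter 5]{Nav18} gives
\begin{equation}\label{gal}
|\irr(X\mid\theta)|\leq k(X/K),\ \text{with equality if and only if the class of $\theta$ lies in $B_0(X/K)$.}
\end{equation}

\begin{lem}\label{bog}
We have $B_0(\Gamma)=0$ in each of the following cases.
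\begin{enumerate}
\item $\Gamma$ is a complex reflection group.
\item $\Gamma$ has an abelian normal subgroup with cyclic quotient.
\item $\Gamma=\langle C,a,b\rangle$ is a $2$-group, $C$ is cyclic and normal, $\Gamma/C$ is abelian, $a$ inverts $C$, and $a^2\in C$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Bog88}, $B_0(\Gamma)$ is the unramified Brauer group of $V/\Gamma$ for any faithful representation $V$. In case (i) this quotient can be taken to be an affine space. Case (ii) is \cite[Lemma 4.9]{Bog88}.

For (iii), let $\wh\Gamma$ be the central extension by $Z=\mathbb C^\times$ given by a class in $B_0(\Gamma)$. A commutator of $\wh\Gamma$ that lies in $Z$ is trivial, and we must show that $[\wh\Gamma,\wh\Gamma]\cap Z=1$. Lift $a,b$ to $\wh\Gamma$, let $\wh C$ be the abelian preimage of $C$, and put $u=[b,a]$.

Suppose that the image of $u$ is a square in $C$. After multiplying $b$ by an element of $\wh C$, we may assume that $a$ and $b$ commute. Then $[\wh\Gamma,\wh\Gamma]=[\wh C,b][\wh C,a]$. This group consists of the commutators $[ax,by]=[x,b][y,a]^{-1}$ with $x,y\in\wh C$, and we are done.

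Otherwise the image of $u$ generates $C\neq1$. The image of $a^2$ in $C$ has order at most $2$, so $a^2$ is central, and $[b,a^2]=1$ gives $u^a=u^{-1}$. Write $u^b=u^{2j-1}z$ with $z\in Z$. Then $z=[b^2u^j,a]$, so $z=1$ and $[\wh\Gamma,\wh\Gamma]=\langle u\rangle$. The elements of $\langle u\rangle\cap Z$ are even powers $u^{2i}=[u^{-i},a]$, and so are trivial.
\end{proof}

\begin{lem}\label{refl}
Let $W\unlhd Y$ be finite groups. Suppose that $Y$ has a complex representation $V$ on which $W$ acts faithfully as a reflection group with no factor $G(3,3,3)$. Then every $\phi\in\irr(W)$ extends to $Y_\phi$.
\end{lem}

\begin{proof}
It suffices to extend $\phi$ to its stabiliser in $\mathcal N=N_{\operatorname{GL}(V)}(W)$. The group $\mathcal N$ is the product of $\operatorname{GL}(V^W)$ and of wreath products of the normalisers of the irreducible factors with symmetric groups. So we may assume that $W$ is irreducible. Then $\mathcal N/\mathbb C^\times W$ is cyclic or isomorphic to $S_3$, by the classification of these normalisers (see \cite[Proposition 3.13]{BMM99}). An extension of $\phi$ to the central product $\mathbb C^\times W$ is $\mathcal N_\phi$-invariant. It extends further because $\mathcal N_\phi/\mathbb C^\times W$ has trivial Schur multiplier.
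\end{proof}

We turn to reductive groups, following \cite{CE04,GM20}. Let $F$ be a Frobenius endomorphism for an $\mathbb F_q$-structure in characteristic $p$. For an $F$-stable group $\bH$ we write $H=\bH^F$. Throughout, $\ell\neq p$ is odd and $e$ is the order of $q$ modulo $\ell$. The \emph{$e$-split} Levi subgroups are the centralisers of $\Phi_e$-tori. An irreducible character is \emph{$e$-cuspidal} if its Lusztig restrictions to proper $e$-split Levi subgroups all vanish. An \emph{$e$-cuspidal pair} $(\bL,\lambda)$ consists of an $e$-split $\bL$ and an $e$-cuspidal $\lambda\in\irr(L)$. Its \emph{series} $\E(H,(\bL,\lambda))$ is the set of constituents of $R_{\bL}^{\bH}\lambda$.

Let $\bL$ be an $F$-stable Levi complement of a parabolic subgroup of $\bH$ with unipotent radical $\mathbf U$. Let $\cR_{\bH}$ be the Lefschetz character of $H\times L$ on $\{h\in\bH\mid h^{-1}F(h)\in\mathbf U\}$, so that $\langle R_{\bL}^{\bH}\lambda,\chi\rangle=\langle\cR_{\bH},\chi\times\ol\lambda\rangle$. Automorphisms that commute with $F$ and are induced by elements of $\bL$ also act on this variety. In particular, if $\K$ is a connected $F$-stable subgroup containing $[\bH,\bH]$, then $\cR_{\K}$ is a virtual character of $K*L$, and
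\begin{equation}\label{dl}
\cR_{\bH}=\ind_{K*L}^{H\times L}\cR_{\K}.
\end{equation}
Lusztig restriction is transitive and respects Lusztig series. It commutes with uniform projection, and with restriction to $r$-regular elements for primes $r\neq p$. Moreover
\begin{equation}\label{curtis}
\sR_{\bL}^{\bH}\chi(g)=\chi(g)\qquad\text{if $g\in L$ and $C^\circ_{\bH}(g_{p'})\leq\bL$.}
\end{equation}

Let $r\neq p$ be a good prime not dividing $|(Z(\bH)/Z^\circ(\bH))^F|$. These conditions pass to Levi subgroups. Let $\E(H,r')$ be the union of the Lusztig series of $r'$-elements. Its members are trivial on $Z(H)_r$, and their restrictions form a basis of the class functions on $r$-regular elements \cite{GH91}. Suppose that $x\in H$ is an $r$-element with $C_{\bH}(x)=\bL$, and that $\zeta\in\E(H,r')$. By \eqref{curtis} we have $\zeta(xy)=\sR^{\bH}_{\bL}\zeta(y)$ for $r$-regular $y\in L$. Brauer's second main theorem now shows that
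\begin{equation}\label{second}
\text{every constituent of $\sR^{\bH}_{\bL}\zeta$ lies in an $r$-block inducing to the $r$-block of $\zeta$.}
\end{equation}

Let $\G$ be semisimple and simply connected. Consider the group of abstract automorphisms of $\G$ generated by the bijective endomorphisms that commute with $F$. We define $\A(\G)$ as its quotient by those elements that act as a power of $F$ on each $F$-orbit of simple factors. An \emph{overgroup} of $G$ is a finite group $X\unrhd G$ with a homomorphism $X\to\A(\G)$ that extends the natural one on $G$ and induces the conjugation action on $G$.

When $\G$ is simple we fix the usual regular embedding $\G\leq\wt\G$ and put $A=\wt G\rtimes E$, where $E$ is the group of field and graph automorphisms. We take $\wt\G=\G$ if there is an exceptional graph automorphism. Then $\A(\G)=A/Z(\wt G)$. The group $E$ is cyclic, except in untwisted types $A$, $D$ and $E_6$, where it is the product of a cyclic group and the symmetry group of the diagram. Restriction from $\wt G$ to $G$ is multiplicity free, and likewise for Levi subgroups \cite{Lus88}.

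Every $J$ with $G\leq J\leq\wt G$ is a central quotient of $\bJ^F$, for a connected reductive group $\bJ$ with derived group $\G$. Indeed, put $\mathbf T=\wt\G/\G$, and pull back $\wt\G\to\mathbf T$ along the isogeny $\mathbf T/(J/G)\to\mathbf T$ given by $t\mapsto t^{-1}F(t)$. We may therefore apply Lusztig induction to $J$ and its Levi subgroups, which we denote by $L_J=J\cap\wt\bL$.

We finish with the $\ell$-local structure. Closely related statements appear in \cite[Chapter 13]{CE04} and \cite{RosBrown}.

\begin{lem}\label{local}
Let $\G$ and $\ell$ be as in Theorem \ref{A}.
\begin{enumerate}
\item If $Q\leq G$ is an elementary abelian $\ell$-group, then $C_{\G}(Q)$ is an $e$-split Levi subgroup.
\item If $\bL$ is $e$-split and $Q(\bL)=\{x\in Z(\bL)^F\mid x^\ell=1\}$, then $C_{\G}(Q(\bL))=\bL$.
\item The $e$-cuspidal characters of $G$ have defect zero.
\end{enumerate}
\end{lem}

\begin{proof}
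(i) As $\G$ is simply connected and $\ell$ is good, $\M=C_{\G}(Q)$ is a Levi subgroup. The group $Z(\M)/Z^\circ(\M)$ is a quotient of $Z(\G)$, so $Q$ lies in $\mathbf S=Z^\circ(\M)$. Write $F=q\varphi$ on $\mathbf S$, with $\varphi$ of finite order. Since $\ell$ does not divide the order of $F$ on the Dynkin diagram, the $\ell$-part of $\varphi$ is induced by some $n\in N_{\G}(\mathbf S)$. Now $\varphi$ acts on $Q$ as a scalar, so $n\in C_{\G}(Q)=\M$. Thus $\varphi$ has order prime to $\ell$. Hence $Q\leq\mathbf S_{\Phi_e}$ and $\M=C_{\G}(\mathbf S_{\Phi_e})$.

(ii) For $Q=Q(\bL)$ we obtain $Q\leq Z^\circ(\M)_{\Phi_e}\leq Z^\circ(\bL)_{\Phi_e}$. These $\Phi_e$-tori have the same rational points of order $\ell$. So they are equal, and $\M=\bL$.

(iii) By (i) and \eqref{curtis}, such a character vanishes on all $\ell$-singular elements.
\end{proof}

\section{An auxiliary prime}\label{s2}

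Let $\bH$ be connected reductive, and let $w$ be the order of its Weyl group. Choose a prime $s$ that is congruent to $1$ modulo $e$ and modulo the orders of $q^{-1}F$ on all $F$-stable maximal tori. We take $s$ large in terms of $(\bH,F)$ and of any overgroup under consideration. Put $H'=\bH^{F^s}$; in this section a dash never denotes a derived subgroup. The maps $F$ and $F^s$ give the same order polynomial, so $|H'|\equiv|H|\pmod s$. Thus $F$ acts coprimely on $H'$ with fixed points $H$. We write $\chi\mapsto\chi'$ for the Glauberman bijection from $\irr(H)$ to the set of $F$-fixed characters of $H'$ \cite[Chapter 13]{Isa76}.

By Zsigmondy's theorem there is a prime $r$ such that $q$ has order $es$ modulo $r$. Then $r>s$, so $r\nmid|H|$, and $q^s$ has order $e$ modulo $r$. Since $r$ is large, the Sylow $r$-subgroups of $H'$ are abelian, and the centralisers in $\bH$ of the $r$-subgroups of $H'$ are exactly the $e$-split Levi subgroups for $F^s$ \cite[Chapter 13]{CE04}. An $F$-stable Levi subgroup is $e$-split for $F$ if and only if it is so for $F^s$. If $\M$ is $e$-split, then each root outside $\M$ is non-trivial on $Z(M')_r$. So at least half of the elements $x$ of $Z(M')_r$ satisfy $C_{\bH}(x)=\M$. We call these elements \emph{generic}. All blocks in this section are $r$-blocks.

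Let $\tau$ be the cyclic shift of $\bH^s$. Then $H'\cong(\bH^s)^{\tau F}$, and $\tau$ acts on this group as $F^{-1}$. Let $\M$ be an $F$-stable Levi complement of a parabolic subgroup $\mathbf P$. We write $\sR'_{\M}$ for Lusztig restriction from $H'$ to $M'$, taken in $(\bH^s,\tau F)$ with respect to $\mathbf P^s$.

\begin{lem}[cf.\ \cite{Dig99,Cot26}]\label{cong}
For $\chi\in\irr(H)$ and $\eta\in\irr(M)$, with Glauberman signs $\epsilon_\chi$ and $\epsilon_\eta$, we have
$\langle\sR'_{\M}\chi',\eta'\rangle\equiv\epsilon_\chi\epsilon_\eta\langle\sR^{\bH}_{\M}\chi,\eta\rangle\pmod s$.
\end{lem}

\begin{proof}
The group $(H'\times M')\rtimes\langle\tau\rangle$ acts on the variety defining $\sR'_{\M}$, and the fixed points of $\tau$ form the variety defining $\sR_{\M}^{\bH}$. By \cite[Theorem 3.2]{DL76}, the Lefschetz number of $g\tau$ is $\cR_{\bH}(g)$ for $g\in H\times M$. The canonical extension of $\chi'\times\ol{\eta'}$ takes the value $\epsilon_\chi\epsilon_\eta(\chi\times\ol\eta)(g)$ at $g\tau$. The average of a class function over the coset of $\tau$ equals its average over these elements $g\tau$. Hence the right-hand side is the trace of $\tau$ on the virtual multiplicity space of $\chi'\times\ol{\eta'}$. The left-hand side is the dimension of that space.
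\end{proof}

The partition into series given by the next result was obtained, under some restrictions, in \cite{RosCount}. What we need most is part (iii).

\begin{prop}\label{series}
To each $\chi\in\irr(H)$ one can attach an $H$-class of $e$-cuspidal pairs $(\bL,\lambda)$, its \emph{support}, with the following properties for all choices of parabolic subgroups.
\begin{enumerate}
\item $\sR^{\bH}_{\bL}\chi$ is a non-zero multiple of the sum of the $N_H(\bL)$-conjugates of $\lambda$.
\item If $\M$ is $e$-split, every constituent of $\sR^{\bH}_{\M}\chi$ has support $H$-conjugate to $(\bL,\lambda)$.
\item $(Z(L')_r,\bl(\lambda'))$ is a maximal Brauer pair of $\bl(\chi')$. Two characters have the same support if and only if their lifts lie in the same block.
\end{enumerate}
In particular, $\E(H,(\bL,\lambda))$ is the set of characters with support $(\bL,\lambda)$.
\end{prop}

\begin{proof}
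By Glauberman's lemma, $B=\bl(\chi')$ has an $F$-stable maximal Brauer pair $(D,b)$, unique up to $H$-conjugacy. The group $\bL=C_{\bH}(D)$ is $F$-stable and $e$-split, and $b$ has the central defect group $D=Z(L')_r$. The unique character of $b$ that is trivial on $D$ is $F$-fixed. We write it as $\lambda'$ and define the support to be $(\bL,\lambda)$. This gives (iii).

The Glauberman correspondence commutes with Galois automorphisms, so $\chi'$ is $r$-rational. The $r$-part $t$ of its semisimple label is therefore conjugate to all generators of $\langle t\rangle$. As $r-1>w$, we get $t=1$, that is, $\chi'\in\E(H',r')$.

Let $\eta$ be a constituent of $\sR^{\bH}_{\M}\chi$. As $s$ is large, $\eta'$ is a constituent of $\sR'_{\M}\chi'$ by Lemma \ref{cong}. By \eqref{second}, applied to a generic element, $(Z(M')_r,\bl(\eta'))$ is a $B$-Brauer pair. A maximal Brauer pair of $\bl(\eta')$ is then a self-centralising $B$-Brauer pair. It is maximal for $B$ because $D$ is abelian. This proves (ii).

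For $\M=\bL$, the same use of \eqref{second} shows that all constituents of $\sR'_{\bL}\chi'$ are conjugate to $\lambda'$ under $N=N_{H'}(D)$. We have $\chi'(xy)=\sR'_{\bL}\chi'(y)$ for all generic $x\in D$ and $r$-regular $y\in L'$. Hence $\sR'_{\bL}\chi'$ is $N$-invariant, say $m$ times the orbit sum of $\lambda'$. No character of $B$ vanishes on a major subsection \cite[(4C)]{Bra68}, so $m\neq0$. Summing over the same elements $x$ and $y$ gives
\[1\geq\frac1{|N|}\sum_{x,y}|\chi'(xy)|^2\geq\frac{m^2}{2\,|N_{\lambda'}:L'|},\]
so $m^2\leq2w$. As $|N:L'|<s$, we have $N=N_H(\bL)L'$. Since $s$ is large, the congruences of Lemma \ref{cong} for $\bL$ are equalities, and (i) follows.

By (i) and (ii), $\chi$ is $e$-cuspidal if and only if $\bL=\bH$. Applied to $\lambda$, whose lift has central defect, this shows that $\lambda$ is $e$-cuspidal.
\end{proof}

Thus $\chi$ fails to be $e$-cuspidal exactly when $\sR^{\bH}_{\M}\chi(1)\neq0$ for some proper $e$-split $\M$. By \eqref{dl}, $\chi$ is $e$-cuspidal if and only if its constituents on $[\bH,\bH]^F$ are.

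The next proposition is the only place where (AWC) is used.

\begin{prop}\label{count}
Let $\G$ be simple and simply connected, let $G\leq J\leq\wt G$, and let $\E_J$ be the series of an $e$-cuspidal pair $(\bL,\lambda)$ of $J$. Let $X$ be an overgroup of $G$ with normal subgroups $U\leq K$, where $G\leq K$. Assume that $U$ maps trivially to $\A(\G)$ and that $K/U=J$ as overgroups of $G$. Let $\xi\in\irr(K/G)$ restrict irreducibly to $U$, and let $K_0$ be the preimage of $L_J$ in $K$. Then
\[|\irr(X\mid\xi\E_J)|=|\irr(X_{\bL}\mid\xi_{K_0}\lambda)|.\]
\end{prop}

\begin{proof}
As $s\nmid|\A(\G)|$, the action of $\A(\G)$ on $G$ lifts canonically to an action on $G'$ that commutes with $F$. For any overgroup $Y$ we can thus form $Y'=(G'\rtimes Y)/\{(g^{-1},g)\mid g\in G\}$. On this group $F$ acts coprimely with fixed points $Y$.

The group $\bJ^{F^s}$ is the product of $G'\bJ^F$ and its centre, and an $F$-fixed character of the centre is determined by its restriction to the fixed points. So Proposition \ref{series}(iii) also holds for $J'$, with $D=Z(\bL^{F^s})_r\leq G'$. Since $U$ is an $r'$-group, multiplication by $\xi$ identifies the blocks and Brauer pairs of $J'$ with those of $K'$ above $\xi_U$. Hence the lifts of $\xi\E_J$ are the $F$-fixed characters of a single block $c$ of $K'$, with maximal Brauer pair $(D,c_0)$, where $c_0=\bl(\xi\lambda')$. The only $F$-fixed character of $c_0$ is $\xi\lambda'$, because $F$ has no non-trivial fixed point on $D$.

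The blocks of $X'$ covering $c$ have defect group $D$, as $r\nmid|X:K|$. By the Harris--Kn\"orr theorem, their Brauer correspondents are the blocks of $N_{X'}(D)$ covering $c_0$. By (AWC), these two unions of blocks have the same number $n$ of irreducible Brauer characters. Since $n\leq w|X:K|<s$, all these Brauer characters are $F$-fixed.

In either union, the number of $F$-fixed ordinary characters is the trace of $F$ on their span. By Brauer's second main theorem, the span is the direct sum of its parts supported on the various $r$-sections. An $F$-stable class contains an $F$-fixed element, and $r\nmid|X|$. So $F$ stabilises only the section of $1$, and both traces equal $n$. Finally, $N_{X'}(D)^F=X_{\bL}$, and the Glauberman correspondence respects lying over normal subgroups \cite[Theorem 13.29]{Isa76}. The result follows.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s3}

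We prove a more precise statement. Its last part will be used to control $\ell$-blocks.

\begin{theo}\label{main}
Let $\G$, $\ell$ and $(\bL,\lambda)$ be as in Theorem \ref{C}, and put $\E=\E(G,(\bL,\lambda))$ and $N=G_{\bL,\lambda}$. Let $X$ be an overgroup of $G$ and put $Y=X_{\bL,\lambda}$. For a suitable parabolic subgroup defining $\cR_{\G}$, there is a character $\mu$ of $G*Y$ such that:
\begin{enumerate}
\item $\mu_{G\times N}=\sum_{\chi\in\E}\chi\times\ol{\Omega(\chi)}$ for a defect preserving bijection $\Omega:\E\to\irr(N\mid\lambda)$;
\item $(y,y)\in\ker\mu$ whenever $y\in Y$ maps trivially to $\A(\G)$;
\item if $L\leq Y_0\leq Y$ and $Y_0$ acts on $\G$ through elements of $\bL$, then for each $\chi\in\E$ the components of $\mu$ and $\cR_{\G}$ on $G*Y_0$ above $\chi\times\ol\lambda$ are non-zero multiples of each other.
\end{enumerate}
\end{theo}

It suffices to construct $\mu$ on $G\rtimes\A(\G)_{\bL,\lambda}$ and to pull it back. An $F$-orbit of $n$ simple factors may be replaced by one factor with the Frobenius endomorphism $F^n$. This replaces $e$ by the order of $q^n$ modulo $\ell$ and preserves the Deligne--Lusztig varieties of suitable parabolic subgroups. The group $G\rtimes\A(\G)_{\bL,\lambda}$ is then a direct product of wreath products of the corresponding groups for simple factors with symmetric groups. Tensor products of the representations for the factors, with the symmetric groups permuting them, inherit (i) and (iii).

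So let $\G$ be simple, take $X=A$, and write $I=A_{\bL,\lambda}$. Choose $\wt\lambda\in\irr(\wt L\mid\lambda)$, with series $\wt\E\subseteq\irr(\wt G)$. The group $\irr(\wt G/G)$ acts on characters by multiplication. Put
\[\wt N=\wt G_{\bL,\wt\lambda},\qquad W=\wt N/\wt L,\qquad\I=\big(\irr(\wt G/G)\rtimes A_{\bL}\big)_{\wt\lambda}.\]
Let $V$ be the eigenspace of $q^{-1}F$, for a primitive $e$-th root of unity, on the complexified character group of $Z(\wt\bL)$. Endomorphisms representing elements of $A_{\bL}$ act on $V$, and $F$ acts as a scalar. We rescale the action of a generator of the field (or exceptional graph) automorphisms so that $F$ acts trivially. Then $V$ is a representation of $A_{\bL}/\wt L$.

Let $t\in\wt L^*$ be the semisimple label of $\wt\lambda$, and put $\bC=C_{\wt\G^*}(t)$ and $\bL_t=\bC\cap\wt\bL^*$. Call $(\bL,\lambda)$ \emph{exceptional} if $\G$ has type $E_8$, $\bL\neq\G$, and $\bL_t$ has a factor of type ${}^3D_4$, $E_6$, ${}^2E_6$ or $E_7$. Outside types $E_n$, part (ii) of the next lemma is \cite[Theorem A]{RosHC}, whose approach we follow.

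\begin{lem}\label{jordan}
\begin{enumerate}
\item $W$ acts faithfully on $V$ as a reflection group with no factor $G(3,3,3)$.
\item If $(\bL,\lambda)$ is not exceptional, there is an $\I$-equivariant bijection $\irr(W)\to\wt\E$, $\phi\mapsto\wt\chi_\phi$, with $d(\wt\chi_\phi)=d(\wt\lambda)+d(\phi)$.
\item If $(\bL,\lambda)$ is exceptional, all characters in $\E$ and in $\irr(N\mid\lambda)$ have defect $d(\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\bL\neq\G$. Write $\chi\mapsto\chi_t$ for the Jordan decomposition of $\wt G$ and of its Levi subgroups. It preserves defects and is compatible with automorphisms and linear characters (\cite[Theorem 7.1]{DM90}, \cite[Theorem 3.1]{CS13}). By \cite[Proposition 1.10]{CE99}, $(\bL_t,\wt\lambda_t)$ is a unipotent $e$-cuspidal pair of $\bC$, and $Z^\circ(\bL_t)_{\Phi_e}=Z^\circ(\wt\bL^*)_{\Phi_e}$. Duality therefore identifies $W$, acting on $V$, with the relative Weyl group of this pair, compatibly with $\I$. These groups are listed in \cite[Section 3]{BMM93}, and (i) follows.

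By \cite[Theorem 3.2]{BMM93} and \cite[Theorem 3.4]{CS13}, the series of $(\bL_t,\wt\lambda_t)$ is in equivariant bijection with $\irr(W)$. The character attached to $\phi$ has defect $d(\wt\lambda_t)+d(\phi)$. Indeed, by \cite[Section 5]{BMM93} the ratio of its codegree to that of $\wt\lambda_t$ is a rational multiple of a product of powers of $q$ and of values $\Phi_n(q)$ with $n\neq e$. At a primitive $e$-th root of unity $\zeta$ this expression equals $|W|/\phi(1)$, up to a root of unity, and $\Phi_n(q)$ and $\Phi_n(\zeta)$ have the same $\ell$-adic valuation. For (ii) it remains to show that Jordan decomposition maps $\wt\E$ onto this series.

Let $\chi\in\E(\wt G,t)$ have support $(\M,\eta)$, chosen with $\eta\in\E(M,t)$. Comparing multiplicities in Deligne--Lusztig characters, we see from Proposition \ref{series}(i) that $\sR^{\bC}_{\M_t}\chi_t$ has the same uniform projection as a non-zero multiple of the $N_C(\M_t)$-orbit sum of $\eta_t$. So $\sR^{\bC}_{\M_t}\chi_t$ has non-zero degree, while its Lusztig restrictions to smaller $e$-split Levi subgroups have degree zero. By Proposition \ref{series}, $\chi_t$ has support $(\M_t,\nu)$ for some $\nu$, and the orbit sums of $\nu$ and $\eta_t$ have proportional uniform projections.

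Uniform projections from different families are orthogonal, so we may take $\nu$ in the family of $\eta_t$. The group $N_C(\M_t)$ normalises each factor of $\M_t$ that is not of type $A$. Unipotent characters of type $A$, and those moved by a diagram automorphism, form families on their own. Hence an orbit meets each family at most once, and $\nu$ and $\eta_t$ have proportional uniform projections. In classical types, the members of a family have distinct uniform projections of equal norm \cite[Section 4.4]{GM20}, and these have positive degree. Thus $\nu=\eta_t$ if all factors of $\M_t$ are classical, where ${}^3D_4$ does not count as classical. As $\M^*$ is the centraliser of $Z^\circ(\M_t)_{\Phi_e}$, this proves (ii) when all factors of $\bL_t$ are classical.

Otherwise $\G$ has type $E_n$. For $n=6,7$, a centraliser that is not a Levi subgroup has only factors of type $A$, or has type $D_6A_1$ or $D_4A_1^2$ in $E_7$. None of these has a Levi factor ${}^3D_4$; note that triality permutes the three factors $A_1$ orthogonal to $D_4$ in $E_7$ transitively. So $\bC$ is a Levi subgroup. We may then use Lusztig induction from its dual, twisted by the linear character attached to $t$, as the Jordan decomposition. This commutes with Lusztig induction by transitivity, since the choice of parabolic subgroups is irrelevant here \cite{BM11,Tay18}. This proves (ii).

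In the exceptional case, $N_G(\bL)/L$ acts faithfully on a lattice of rank at most $4$, so its order is prime to $\ell\geq7$. For $\chi\in\E$ we get $d(\chi)=d(\nu)$, with $\nu$ in the family of $\lambda_t$. The characters $\nu$ and $\lambda_t$ agree on the factors of type $A$. On the one remaining factor both have defect zero, by Lemma \ref{local}(iii). This gives (iii).
\end{proof}

Until the final step we assume that $(\bL,\lambda)$ is not exceptional.

\begin{prop}\label{ext}
The character $\wt\lambda$ has an $\I$-invariant extension $\wt\Lambda$ to $\wt N$.
\end{prop}

\begin{proof}
Let $U$ be the group of $|\wt G/G|$-th roots of unity, with its natural character $\xi$. Let $z\in\irr(\wt G/G)$ act on $K=\wt G\times U$ by $(g,u)\mapsto(g,z(g)^{-1}u)$. Then $\I$ acts on $K$, and $\chi\mapsto\chi\times\xi$ is equivariant. For $b\in\I$, apply Proposition \ref{count} to $X=K\rtimes\langle b\rangle$. By Lemma \ref{jordan}(ii), the left-hand side is $k(W\rtimes\langle b\rangle)$. The inertia quotient of $\wt\lambda\times\xi$ in $X_{\bL}$ is $W\rtimes\langle b\rangle$. By \eqref{gal}, the class of $\wt\lambda\times\xi$ lies in $B_0(W\rtimes\langle b\rangle)$.

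Taking $b=1$ and using Lemma \ref{bog}(i), we see that $\wt\lambda$ extends to $\wt N$. For a reflecting hyperplane $h$, let $W(h)$ be its pointwise stabiliser in $W$, and let $\wt N(h)$ be the preimage of this cyclic group. If $b$ stabilises $h$, then it centralises $W(h)$, so our class vanishes on $W(h)\times\langle b\rangle$. Hence $b$ fixes one extension of $\wt\lambda$ to $\wt N(h)$, and therefore all of them. We can thus choose an $\I$-stable family of extensions of $\wt\lambda$ to the groups $\wt N(h)$.

Restriction is a bijection from the linear characters of $W$ to the $W$-stable families of linear characters of the groups $W(h)$ \cite{Sta77}. So exactly one extension of $\wt\lambda$ to $\wt N$ restricts to the chosen family, and this extension is $\I$-invariant.
\end{proof}

We now descend towards $G$. Put
\[\wh L=\wt L_\lambda,\qquad\wh G=G\wh L,\qquad\wh N=\wt N\cap\wh G,\qquad N^\circ=\wt N\cap G,\]
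so that $W\cong\wh N/\wh L\cong N^\circ/L$. Let $\wh\lambda\in\irr(\wh L)$ be the extension of $\lambda$ that induces to $\wt\lambda$. The group $\irr(\wt G/\wh G)$ lies in $\I$, so $\wt\Lambda$ vanishes outside $\wh N$. Its restrictions to $\wh N$ and $\wh L$ therefore both have norm $|\wt L:\wh L|$. Hence a unique constituent $\Lambda$ of $\wt\Lambda_{\wh N}$ extends $\wh\lambda$. In particular, $\wh N$ is the stabiliser of $\wh\lambda$ in $N_{\wt G}(\bL)$.

It follows that distinct $\wt L$-conjugates of $\wh\lambda$ are not conjugate under $N_{\wh G}(\bL)$. By Proposition \ref{series}, their series in $\wh G$ are disjoint. Since $R^{\wt\G}_{\wt\bL}\wt\lambda$ is induced from the Lusztig induction of $\wh\lambda$, induction is a bijection from the series of $\wh\lambda$ onto $\wt\E$. Let $\wh\chi_\phi$ correspond to $\wt\chi_\phi$. Then
\begin{equation}\label{def}
d(\wh\chi_\phi)=d(\wh\lambda)+d(\phi)=d(\Lambda\phi).
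\end{equation}
For $x\in I$, define $z_x\in\irr(\wh G/G)$ by $z_x\cdot{}^x\wh\lambda=\wh\lambda$. Any extension of $z_x$ to $\wt G$ combines with $x$ to give an element of $\I$. Hence $\wh N\unlhd I$, and
\begin{equation}\label{tw}
z_x\cdot{}^x\Lambda=\Lambda,\qquad z_x\cdot{}^x\wh\chi_\phi=\wh\chi_{{}^x\phi}.
\end{equation}

\begin{prop}\label{diag}
For $\phi\in\irr(W)$, the restriction $\theta_\phi$ of $\wh\chi_\phi\times\ol\Lambda$ to $G*\wh N$ is irreducible and extends to $G*I_\phi$.
\end{prop}

\begin{proof}
Put $X=G*I$, $K=G*\wh N$ and $U=1\times N^\circ$, and let $\xi(g,n)=\ol{\Lambda(n)}$. The first projection makes $X$ an overgroup of $G=G\times1$, with $K/U=\wh G$. The character $\xi_U$ is irreducible. By Gallagher's theorem, the $\theta_\phi=\xi\wh\chi_\phi$ are irreducible and distinct. By \eqref{tw}, the group $\Gamma=I/\wh N\cong X/K$ permutes them as it permutes the $\phi$.

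We compute the right-hand side of Proposition \ref{count}. The inertia group of $\xi_{K_0}\wh\lambda$ in $X_{\bL}$ is $N^\circ*I$, and the first projection gives $(N^\circ*I)/K_0\cong I/\wh L$. Let $\rho$ afford $\Lambda$, and for $x\in I$ let $P_x$ be a matrix with $P_x\rho(n)P_x^{-1}=\rho({}^xn)$ for $n\in N^\circ$. Letting $(nx,x)$ act on matrices by $T\mapsto\rho(n)P_xTP_x^{-1}$, we obtain an extension of $\xi_{K_0}\wh\lambda$ to $N^\circ*I$. Proposition \ref{count} and Lemma \ref{refl} now give
\[\sum_{\phi}|\irr(G*I_\phi\mid\theta_\phi)|=k(I/\wh L)=\sum_\phi k(\Gamma_\phi),\]
where $\phi$ runs over representatives of the $I$-orbits. By \eqref{gal}, the class of each $\theta_\phi$ lies in $B_0(\Gamma_\phi)$.

It remains to show that $B_0(P)=0$ for each subgroup $P\leq\Gamma$ of prime power order. Let $\Gamma_0=(I\cap\wt G)/\wh N$. Then $\Gamma/\Gamma_0$ embeds in $E$. The map $x\mapsto z_x$ identifies $\Gamma_0$ equivariantly with a section of the dual of $\mathcal D=\wt G/GZ(\wt G)$. If the image of $P$ in $E$ is cyclic, Lemma \ref{bog}(ii) applies. If it is a non-cyclic $3$-group, then $\G$ has type $D_4$, so $P\cap\Gamma_0=1$ and $P$ is abelian. Otherwise $P$ is a $2$-group, and its image is generated by a graph automorphism of order $2$ and a field automorphism. If $\mathcal D$ is cyclic, the former inverts it and Lemma \ref{bog}(iii) applies. If $\mathcal D$ is a four-group, the latter centralises it and Lemma \ref{bog}(ii) applies.
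\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $(\bL,\lambda)$ is not exceptional. By Lemma \ref{refl}, each $\phi$ extends to $I_\phi/\wh L$. Together with Proposition \ref{diag}, this gives an extension $\mu_\phi$ of $(\wh\chi_\phi\times\ol{\Lambda\phi})_{G*\wh N}$ to $G*I_\phi$. Choose the $\mu_\phi$ compatibly with $I$-conjugation, and put
\[\mu=\sum_{\phi\in\irr(W)/I}\ind_{G*I_\phi}^{G*I}\mu_\phi .\]
Part (ii) holds because $\wh\chi_\phi$ and $\wh\lambda$ lie over the same character of $Z(\wt G)$.

If $z\wh\chi_\phi=\wh\chi_{\phi'}$ with $z\in\irr(\wh G/G)$, then $z\wh\lambda$ is $N_G(\bL)$-conjugate to $\wh\lambda$ by Proposition \ref{series}. So $z=z_n$ for some $n\in N$, and $\phi'={}^n\phi$ by \eqref{tw}. The homomorphism $n\mapsto z_n$ on $N$ has kernel $N^\circ$. Hence
\[(\wh\chi_\phi)_G=\chi_1+\dots+\chi_a,\qquad a=|N_\phi:N^\circ|,\]
with the $\chi_i$ distinct. These constituents determine, and depend only on, the $N$-orbit of $\phi$.

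By \eqref{dl}, the part of $\cR_{\G}$ on $G*\wh L$ above $\ol\lambda$ is the restriction of $\sum_\phi m_\phi\,\wh\chi_\phi\times\ol{\wh\lambda}$. Here $m_\phi\neq0$ is the multiplicity of $\wh\lambda$ in the Lusztig restriction of $\wh\chi_\phi$. It is constant on $N$-orbits, by \eqref{tw} and Proposition \ref{series}(i). The restriction of $\mu$ is the same sum with $\phi(1)$ in place of $m_\phi$. This proves (iii), and shows that the $\chi_i$ make up $\E$ as $\phi$ varies.

On $G\times N_\phi$ we have $\mu_\phi=\sum_i\chi_i\times\ol{\psi_i}$, where each $\psi_i$ extends the irreducible character $(\Lambda\phi)_{N^\circ}$. The set of the $\psi_i$ is $\wh L$-stable. For $n\in N_\phi$ we have ${}^n(\Lambda\phi)=z_n^{-1}\Lambda\phi$. Taking commutators of representing matrices, we get ${}^l\psi_i(n)=z_n(l)\psi_i(n)$ for $l\in\wh L$. Every character of $N_\phi/N^\circ$ has the form $n\mapsto z_n(l)$, so the $\psi_i$ are the $a$ distinct extensions. By Clifford theory, $\chi_i\mapsto\ind_{N_\phi}^N\psi_i$ is a bijection $\E\to\irr(N\mid\lambda)$, and $\mu_{G\times N}$ has the form in (i). The codegrees of $\chi_i$ and $\psi_i$ arise from those of $\wh\chi_\phi$ and $\Lambda\phi$ on multiplying by the same factor $a/|\wh G:G|$. So \eqref{def} completes the proof of (i).

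Now let $(\bL,\lambda)$ be exceptional. Then $\wt G=G$, $Z(G)=1$, and $I/N$ is cyclic. For $G\leq X\leq GI$ we have
\[|\irr(X\mid\E)|=\frac1{|X/G|}\sum_{x,y\in X/G}|\E^{\langle x,y\rangle}|,\]
and there is a similar formula for $\irr(N\mid\lambda)$. By Proposition \ref{count} and induction, every subgroup of $I/N$ has as many fixed points on $\E$ as on $\irr(N\mid\lambda)$. So there is an equivariant bijection $\Omega$, and it preserves defects by Lemma \ref{jordan}(iii). As $I/N$ is cyclic, $\sum_\chi\chi\times\ol{\Omega(\chi)}$ extends to $G*I$. Parts (ii) and (iii) are automatic.
\end{proof}

Theorem \ref{C} is the case $J=G$ of the following consequence.

\begin{cor}\label{up}
In the situation of Theorem \ref{main}, let $G\leq J\leq X$. Then
\[\ind_{G*(J\cap Y)}^{J\times J_{\bL}}\mu=\sum_\vartheta\vartheta\times\ol{\Omega_J(\vartheta)}\]
for a defect preserving bijection $\Omega_J:\irr(J\mid\E)\to\irr(J_{\bL}\mid\lambda)$.

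Suppose that $J\unlhd X$, and let $\vartheta'=\Omega_J(\vartheta)$. Then $\Omega_J$ is $Y$-equivariant and $X_\vartheta=JX_{\bL,\vartheta'}$. There are projective representations $\cP_1$ of $X_\vartheta$ and $\cP_2$ of $X_{\bL,\vartheta'}$, associated with $\vartheta$ and $\vartheta'$ and with a common factor set, such that $\Omega_{J_1}$ maps $\operatorname{tr}(\cP_1\otimes\cQ)$ to $\operatorname{tr}(\cP_2\otimes\cQ)$ for $J\leq J_1\leq X_\vartheta$. They take the same scalar on each element of $C_X(J)$ that maps trivially to $\A(\G)$.
\end{cor}

\begin{proof}
By Proposition \ref{series}, we have $X_\chi=GY_\chi$ for $\chi\in\E$. The first assertion follows from Lemma \ref{link} and the Clifford correspondence, since both operations change the defects on the two sides by the same amount.

If $J\unlhd X$, then $X_\vartheta\leq JY$ and $X_{\bL,\vartheta'}\leq J_{\bL}Y$ by the Frattini argument. Inducing $\mu$ to $J*(J_{\bL}Y)$ gives an extension of the multiplicity free character displayed above. So $\Omega_J$ is equivariant, and $\vartheta\times\ol{\vartheta'}$ extends to $J*X_{\bL,\vartheta'}$. Now apply Lemma \ref{link}, transitivity of induction, and Theorem \ref{main}(ii).
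\end{proof}

\section{Proof of Theorem \ref{A} and Corollary \ref{B}}\label{s4}

Let $\G$ and $\ell$ be as in Theorem \ref{A}, and let $A=\wt G\rtimes E$. From now on all blocks are $\ell$-blocks. We begin with a variant of \cite[Theorem 2.5]{CE99}.

\begin{lem}\label{blocks}
Let $G\leq J\leq\wt G$ and let $\bL\leq\M$ be $e$-split. If $\chi\in\irr(M_J)$ has support $(\bL,\lambda)$, then $\bl(\lambda)^{M_J}=\bl(\chi)$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_n$ generate $Q(\bL)$. By Lemma \ref{local}, the groups $C_{\M}(x_1,\dots,x_i)$ form a chain of Levi subgroups from $\M$ to $\bL$. Apply \eqref{second} with $r=\ell$ at each step. For $\zeta\in\E(M_J,\ell')$ and a suitable parabolic subgroup, we find that all constituents of $\sR^{\M}_{\bL}\zeta$ lie in blocks inducing to $\bl(\zeta)$. On $\ell$-regular elements, $\chi$ is a linear combination of such $\zeta$ in $\bl(\chi)$. So the component of $\sR^{\M}_{\bL}\chi$ in a block not inducing to $\bl(\chi)$ vanishes at $1$. By Proposition \ref{series}(i), the component in $\bl(\lambda)$ does not vanish at $1$.
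\end{proof}

Next we show that condition (b) need only be checked inside $\wt G$. The argument is a form of Dade's theory of block extensions \cite{Dad73}.

\begin{lem}\label{adjust}
For $i=1,2$, let $H_i\leq A$ with $GH_1=GH_2$, and let $\vartheta_i\in\irr(G\cap H_i)$ be $H_i$-invariant. Suppose that $H_i$ has a normal $\ell$-subgroup $Q_i\leq G$ with $C_{GH_i}(Q_i)\leq H_i$. Suppose also that $\cP_1,\cP_2$ satisfy {\rm(a)}, and satisfy {\rm(b)} for those $J$ that lie in $\wt G$. Then $(H_1,G\cap H_1,\vartheta_1)\sim_G(H_2,G\cap H_2,\vartheta_2)$.
\end{lem}

\begin{proof}
The condition on defect groups holds because they contain $Q_i$. We may assume that the values of $\alpha$ are roots of unity. Let $\mathcal G$ be the finite central extension of $GH_1$ defined by $\alpha$. It contains $G$ as a normal subgroup, and the $\cP_i$ become representations of subgroups $\mathcal H_i$. Let $\mathbb F$ be the residue field of the algebraic integers at a maximal ideal above $\ell$. The algebra $Z=(\mathbb F\mathcal G)^G$ is graded by $\Delta=GH_1/G$.

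For a $G$-class $C\subseteq\mathcal G$, the sum of $C\cap\mathcal H_i$ acts under $\cP_i$ as an algebraic integer. Reduction gives a linear map $\omega_i:Z\to\mathbb F$. It factors through the Brauer homomorphism at $Q_i$, so it is an algebra homomorphism. It is invariant under $\mathcal G=G\mathcal H_i$. By the definition of block induction, (b) holds for all $J$ if $\omega_1=\omega_2$. Conversely, (b) for $J/G=\langle\gamma\rangle$ implies that $\omega_1=\omega_2$ on $Z_\gamma$, since the $G$-classes in $\gamma$ are $J$-classes. So the $\omega_i$ agree on $Z_\gamma$ whenever $\gamma\subseteq\wt G$.

Let $n=|\Delta|$. For $z,z'\in Z_\gamma$, the elements $z^n$ and $z'z^{n-1}$ lie in $Z_1$. Hence $\omega_1(z)\neq0$ if and only if $\omega_2(z)\neq0$, and in that case $\nu(\gamma)=\omega_1(z)/\omega_2(z)$ depends only on $\gamma$. The degrees of such elements form a normal subgroup $R$ of $\Delta$. The map $\nu:R\to\mathbb F^\times$ is a $\Delta$-invariant homomorphism that factors through the image of $R$ in $E$.

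The image $\ol\Delta$ of $\Delta$ in $E$ is either abelian, or has a derived subgroup of order $3$ that is inverted by some element. In both cases $\nu$ is trivial on the elements of $[\ol\Delta,\ol\Delta]$ where it is defined, and so extends to $\ol\Delta$. Lift an extension to a complex character, and multiply $\cP_2$ by it. Then $\omega_1=\omega_2$, and (a) still holds because $C_A(G)=Z(\wt G)$.
\end{proof}

Let $\sigma=\{\G=\M_0>\dots>\M_n=\M\}$ be a chain of $e$-split Levi subgroups. The group $\K=[\M,\M]$ is simply connected, and $A_\sigma$ is an overgroup of $K$. The $e$-split Levi subgroups of $\K$ are the groups $\bL\cap\K$ with $\bL\leq\M$ $e$-split.

\begin{prop}\label{step}
Let $\bL<\M$ be $e$-split, put $\rho=\sigma\cup\{\bL\}$, and let $\E\subseteq\irr(K)$ be the series of an $e$-cuspidal pair $(\bL\cap\K,\lambda)$. Corresponding characters under $\Omega_{G_\sigma}:\irr(G_\sigma\mid\E)\to\irr(G_\rho\mid\lambda)$ satisfy
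\[(A_{\sigma,\vartheta},G_\sigma,\vartheta)\sim_G(A_{\rho,\vartheta'},G_\rho,\vartheta').\]
\end{prop}

\begin{proof}
Corollary \ref{up}, applied to $\K$ and $G_\sigma\unlhd A_\sigma$, gives $\cP_1,\cP_2$ satisfying (a). We use Lemma \ref{adjust} with $Q_1=Q(\M)$ and $Q_2=Q(\bL)$. It suffices to show that $\bl(\psi_1)^J=\bl(\psi_2)^J$ whenever $G\leq J\leq\wt G$ and $\psi_2=\Omega_{J_\sigma}(\psi_1)$.

Put $Y_0=(L_J)_\lambda$, so that $K*Y_0\leq M_J\times L_J\leq J_\sigma\times J_\rho$. By Frobenius reciprocity, $\psi_1\times\ol{\psi_2}$ and $\mu$ have a common constituent on $K*Y_0$. The same then holds for some $\chi_J\times\ol{\lambda_J}\in\irr(M_J\times L_J)$ below $\psi_1\times\ol{\psi_2}$. The character $\lambda_J$ lies over $\lambda$, so it is $e$-cuspidal. By \eqref{dl}, Clifford theory and Theorem \ref{main}(iii),
\[\langle R^{\M}_{\bL}\lambda_J,\chi_J\rangle=\sum_\chi c_\chi\,\langle\mu_\chi,\chi_J\times\ol{\lambda_J}\rangle_{K*Y_0}.\]
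Here $\chi$ runs over the members of $\E$ below $\chi_J$, and $\mu_\chi$ is the component of $\mu$ on $K*Y_0$ above $\chi$. The coefficient $c_\chi$ is non-zero and has the sign of $\sR^{\K}_{\bL\cap\K}\chi(1)$. These $\chi$ are $L_J$-conjugate, so the signs agree and the sum is non-zero. Thus $\chi_J$ has support $(\bL,\lambda_J)$.

We have $M_J=C_J(Q_1)$ and $L_J=C_J(Q_2)$, so $\bl(\psi_1)$ and $\bl(\psi_2)$ are induced from $\bl(\chi_J)$ and $\bl(\lambda_J)$. Lemma \ref{blocks} now gives $\bl(\psi_1)^J=\bl(\chi_J)^J=\bl(\lambda_J)^J=\bl(\psi_2)^J$.
\end{proof}

The final cancellation follows the pattern of \cite{RosCount,RosBrown}.

\begin{proof}[Proof of Theorem \ref{A}]
We have $A/Z(\wt G)=\operatorname{Aut}(G)$. By \cite[Lemma 3.8 and Theorem 5.3]{Spa17}, it suffices for $G$ to consider the embedding $G\unlhd A$. Let $B$ be a block of positive defect.

We may restrict to chains of elementary abelian subgroups (\cite[Proposition 3.3]{KR89}, \cite[Proposition 6.10]{Spa17}). By Lemma \ref{local}, $Q\mapsto Q(C_{\G}(Q))$ is an $A$-equivariant closure operator on these subgroups. Given a chain with a term that is not closed, take the last such term, and insert its closure if absent or delete it if present. This involution changes the parity and preserves the stabiliser in $A$, so these chains cancel. By Lemma \ref{local}, the remaining chains correspond to the descending chains of $e$-split Levi subgroups that start with $\G$.

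Let $\sigma$ be such a chain, with last term $\M$, and let $\vartheta\in\irr(G_\sigma)$. Call $(\sigma,\vartheta)$ \emph{cuspidal} if $\vartheta$ lies over an $e$-cuspidal character of $K=[\M,\M]^F$. In general, by Proposition \ref{series}, $\vartheta$ determines a unique $G_\sigma$-class of $e$-cuspidal pairs $(\bL\cap\K,\lambda)$. We have $\bL<\M$ exactly when $(\sigma,\vartheta)$ is not cuspidal. On the other hand, a pair $(\sigma\cup\{\bL\},\vartheta')$ is cuspidal exactly when $\vartheta'$ lies over an $e$-cuspidal character of $L\cap K$.

Apply Proposition \ref{step} to representatives of the $A$-orbits of triples $(\sigma,\bL,\lambda)$, and extend by $A$-conjugation. This is consistent, by the equivariance in Corollary \ref{up}. We obtain an $A$-equivariant bijection from the $G$-orbits of non-cuspidal pairs to the $G$-orbits of cuspidal pairs of positive length. It increases the length by one, preserves defects, and gives the relation $\sim_G$. In particular, it preserves the induced block of $G$. The only unmatched pairs are given by the $e$-cuspidal characters of $G$, and none of these lies in $B$, by Lemma \ref{local}(iii). So our matching restricts to the required bijection $\mathcal C^d(B)_+/G\to\mathcal C^d(B)_-/G$ for each $d$.

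Finally, let $Z\leq Z(G)$. As $Z$ is an $\ell'$-group, the chains of $G/Z$ are those of $G$, and its blocks are the blocks of $G$ with $Z$ in their kernel. Moreover $A_Z/Z(\wt G)=\operatorname{Aut}(G/Z)$. The projective representations above, restricted to $A_Z$, factor through $Z$ and still satisfy (a) and (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Let $B$ be the given block, let $Z\leq Z(X)$, and fix $\zeta\in\irr(Z)$ and $d\geq0$. For a chain $\sigma$ of $\ell$-subgroups starting with $Z_\ell$, let $f(\sigma)$ count the characters $\vartheta\in\irr(X_\sigma\mid\zeta)$ of defect $d$ with $\bl(\vartheta)^X=B$. We must show that $\sum(-1)^{|\sigma|}f(\sigma)=0$, summed over the $X$-classes of chains. As before, we may assume that all terms are elementary abelian modulo $Z_\ell$.

Fix the initial segment $\tau$ formed by the terms that meet $S$ trivially. Let $P$ be its last term, and put $C=C_S(P)\unlhd X_\tau$. Cancelling with the operator $Q\mapsto P(Q\cap S)$ on the later terms leaves an alternating sum over the elementary abelian chains of $C$. We show that this inner sum vanishes. If $O_\ell(C)\neq1$, this is the usual cancellation for a normal $\ell$-subgroup.

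So let $O_\ell(C)=1$. Then $P$ induces no non-trivial inner automorphism of $S$. Indeed, it would otherwise centralise one such automorphism, and this would give a central $\ell$-element of $C$. As $\ell\geq5$ and $\ell\nmid|Z(G)|$, the image of $P$ in $\operatorname{Aut}(S)$ is cyclic, of order $\ell^j$ say. It is generated by a Frobenius endomorphism $F_1$ with $F_1^{\ell^j}=F$. Thus $C$ is a central quotient of $\G^{F_1}$. If $\ell$ divides $|C|$, then Theorem \ref{A} applies to $C$; its proof also covers the two non-perfect possibilities $\operatorname{Sp}_4(2)$ and $G_2(2)$. By (a), (b) and Clifford theory, the contributions above the blocks of $C$ of positive defect cancel.

It remains to see that blocks of $C$ of defect zero do not contribute. A block of $X_\tau$ that induces to $B$ covers a block $b$ of $C_X(P)$ such that $(P,b)$ is a $B$-Brauer pair. Choose a maximal pair above it, with defect group $D$. Since $B$ covers a block of positive defect, $D\cap S\neq1$, and so $T=C_{D\cap S}(P)\neq1$. The Brauer homomorphism at $T$ does not annihilate $b$, but it annihilates every block of $C$ of defect zero. Hence $b$ covers no such block.
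\end{proof}

\end{document}
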